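\documentclass[oneside,british]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\ee}{\mathrm e}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Power laws for the devil's staircase]{Exact power laws for the steps of the devil's staircase of critical circle maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the mode-locking intervals in analytic families of critical circle maps. For families with negative Schwarzian derivative, such as Arnold's, the number of intervals of length at least $\e$ is asymptotic to $C\e^{-D}$. In particular, the set of non-locked parameters is Minkowski measurable. Further, the total length of the intervals of period larger than $Q$ is asymptotic to $C'Q^{2-\delta}$, and the other moments of the lengths obey power laws with a real-analytic exponent. For arbitrary analytic families these laws hold near every irrational parameter. Thus two scaling laws found numerically by Jensen, Bak and Bohr are exact asymptotic formulae, without oscillating or logarithmic corrections. The proof describes the staircase by a non-lattice H\"older potential over an infinite alphabet and applies a renewal theorem of Kesseb\"ohmer and Kombrink.
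\end{abstract}
\subjclass[2020]{37E10, 37E20, 28A75, 37D35}
\keywords{Critical circle map; mode locking; Minkowski measurability; renewal theorem; scaling function}
\maketitle

\section{Introduction}

The rotation number of a family of critical circle maps, viewed as a function of the parameter, is a devil's staircase. It is constant on an interval $T_{p/q}$ for each rational $p/q$, and these \emph{steps} model frequency locking at the onset of chaos. The standard example is Arnold's family
\begin{equation}\label{eq:arnold}
 f_t(x)=x+t-\frac1{2\pi}\sin 2\pi x,\qquad t\in[0,1].
\end{equation}

Our aim is to count the steps. Jensen, Bak and Bohr \cite{JBB83,JBB84} found two scaling laws numerically. The total length of the steps shorter than $\e$ behaves like $\e^{1-D}$ with $D\approx0.87$, and the mean length of a step of period $q$ behaves like $q^{-\delta}$ with $\delta\approx2.29$. An exponent, like a fractal dimension, determines such a quantity only up to subpolynomial factors. These factors matter: already for the middle third Cantor set the rescaled gap counting function oscillates for ever. To our knowledge it has remained open, for every family, whether the two laws hold as asymptotic formulae. We show that they do. For \eqref{eq:arnold} the limits
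\[
 \lim_{\e\to0}\e^{D}\,\#\{p/q: |T_{p/q}|\ge\e\}
 \quad\text{and}\quad
 \lim_{Q\to\infty}Q^{\delta-2}\Bigl(1-\sum_{q\le Q}|T_{p/q}|\Bigr)
\]
exist and are positive and finite, and we give formulae for them (Thms.~\ref{thm:length} and \ref{thm:period}). Both exponents are read off from one convex real-analytic function, which depends only on the order of the critical point.

\'Swi\k{a}tek \cite{Swi88} proved that the steps have full measure. Jonker \cite{Jon90} established a cubic law for the steps near a given one. The closest work to ours is that of Graczyk and \'Swi\k{a}tek \cite{GS96}, who made the cubic law uniform and deduced that the Hausdorff dimension of the non-locked set lies in $[1/3,1)$. Their estimates lose a constant factor at each level of the continued fraction expansion, and so they do not yield asymptotics. Convergence and hyperbolicity of renormalisation \cite{dFdM00,Yam03,KY06} describe the scaling along a fixed rotation number, whereas counting requires a sum over all combinatorics. Scaling functions for the staircase and moments of the step lengths were studied numerically in \cite{CSS85,CJKP85,ACK89}.

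The method comes from Kesseb\"ohmer and Kombrink \cite{KK17b}. They obtain the Minkowski content of Apollonian gaskets by giving each power of a parabolic map its own letter and applying a renewal theorem over the resulting infinite alphabet \cite{KK17a}, which extends that of Lalley \cite{Lal89}. Here the letters are continued fraction digits, and the parabolic points are the ends of the steps. The new difficulty is that no conformal system is given on the parameter interval. We construct the potential as a scaling function in the sense of Sullivan \cite{Sul88}. The main point is that two pieces of staircase whose codes end in the same $N$ digits are affine copies of each other up to an error exponentially small in $N$, however large the digits are (Prop.~\ref{prop:copy}). We then prove that the potential is non-lattice by parabolic implosion. We do not compute the exponents, and we obtain no error terms.

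Definitions are collected in Sec.~\ref{sec:defs}, the results are stated in Sec.~\ref{sec:main}, and Sec.~\ref{sec:appl} contains examples. The theorems that we quote are recorded in Sec.~\ref{sec:prelim}. All proofs are given in Sec.~\ref{sec:proofs}.

\section{Basic definitions}\label{sec:defs}

\subsection{Critical families and their steps}
Throughout, $\ell\ge3$ is a fixed odd integer.

\begin{defn}
A \emph{critical family} is a real-analytic map $(t,x)\mapsto f_t(x)$ from $[0,1]\times\R$ to $\R$ such that
\begin{enumerate}[label=(CF-\arabic*),leftmargin=*]
\item $f_t(x+1)=f_t(x)+1$, and $f_t'$ is positive off $\mathbb Z$ and has a zero of order $\ell-1$ at $0$,
\item $\dot f_t:=\partial_tf_t>0$, $f_0(0)=0$ and $f_1(0)=1$.
\end{enumerate}
It has \emph{negative Schwarzian derivative} if every $f_t$ does so off $\mathbb Z$.
\end{defn}

The rotation number $\rho(t)$ of $f_t$ is a continuous non-decreasing function onto $[0,1]$. The preimage of an irrational is a point. The preimage $T_{p/q}$ of a reduced fraction is an interval, the \emph{step} of \emph{period} $q$. Its \emph{centre} is the unique parameter with $f_t^q(0)=p$.

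Let $\Sigma:=\N^\N$. For a finite or infinite word $w$ over $\N$ write $[w]=1/(w_1+1/(w_2+\cdots))$. For $\omega\in\Sigma$ let $t(\omega)$ be the parameter with rotation number $[\omega]$; such parameters are called \emph{irrational}. For a finite word $w$ let $|w|$ be its length, $\overline w$ its reversal and $q(w)$ the denominator of $[w]$. Put
\[
 \Omega_w:=\text{closure of }\{t(w\omega):\omega\in\Sigma\},\qquad
 \Delta(w):=\text{convex hull of }\Omega_w .
\]
For $a\in\N$ the intervals $\Delta(wa)$ and $\Delta(w,a+1)$ are separated by the step $G(wa):=T_{[w,a+1]}$. Its period is $\hat q(wa):=q(wa)+q(w)$. The steps contained in $\Delta(w)$ are the $G(wu)$ with $u\ne\varnothing$, each occurring once. For $w=\varnothing$ these are all $T_{p/q}$ with $0<p/q<1$.

\subsection{Minkowski content and potentials}
A compact set $\Omega\subset\R$ is \emph{Minkowski measurable} of dimension $D$ if
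\[
 \mathcal M(\Omega):=\lim_{\e\to0}\e^{D-1}\,|\{x:\operatorname{dist}(x,\Omega)\le\e\}|
\]
exists and is positive and finite.

Let $\sigma$ be the shift on $\Sigma$ and $S_k\varphi:=\sum_{j<k}\varphi\circ\sigma^j$. A function $\varphi\colon\Sigma\to\R$ is \emph{H\"older} if its oscillation on cylinders of length $n\ge1$ is at most $C\lambda^n$ for some $C>0$ and $\lambda\in(0,1)$. It need not be bounded. It is \emph{summable} if $\sum_a\sup_x\ee^{\varphi(ax)}<\infty$, and its \emph{pressure} is
\[
 P(\varphi):=\lim_{k\to\infty}\frac1k\log\sum_{|u|=k}\sup_{x\in\Sigma}\ee^{S_k\varphi(ux)} .
\]
It is \emph{lattice} if $\varphi+\psi\circ\sigma-\psi$ takes values in a discrete subgroup of $\R$ for some continuous $\psi$. In that case the sums of $\varphi$ over periodic orbits lie in this subgroup.

We will use $\tau(y):=-\log[y]$. This function is positive and H\"older, and $\tau(y)=\log y_1+O(1)$. It is non-lattice, since its values $\log\bigl((a+\sqrt{a^2+4})/2\bigr)$ at the fixed points of $\sigma$ tend to infinity with increments tending to zero.

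\section{Main results}\label{sec:main}

We fix a critical family. Note that words are read backwards in the first theorem.

\begin{thm}[Scaling function]\label{thm:scaling}
For every $y\in\Sigma$ the limits
\[
 \xi(y):=\lim_{n\to\infty}\log\frac{|\Delta(y_n\cdots y_2)|}{|\Delta(y_n\cdots y_1)|},
 \qquad
 g(y):=\lim_{n\to\infty}\frac{|G(y_n\cdots y_1)|}{|\Delta(y_n\cdots y_1)|}
\]
exist, and they depend on the family only through $\ell$. The function $\xi$ is non-negative, H\"older and non-lattice, and $\xi(y)=3\log y_1+O(1)$. The function $\log g$ is bounded and H\"older.
\end{thm}

\begin{prop}\label{prop:beta}
For each $s\in\R$ there is a unique $\beta(s)$ with $P(-s\xi-\beta(s)\tau)=0$. The function $\beta$ is real-analytic, convex and strictly decreasing. It satisfies $\beta(s)>1-3s$ and $\beta(0)=2$, and it has a zero $D\in(1/3,1)$.
\end{prop}

Let $\mu_s$ be the invariant Gibbs state of $-s\xi-\beta(s)\tau$. In Sec.~\ref{sec:renorm} an integer $n_0$ is attached to the family. We call a word $w$ \emph{admissible} if $|w|\ge n_0$ or if the family has negative Schwarzian derivative. Every irrational parameter is interior to $\Delta(w)$ for some admissible $w$. It is part of the next two theorems that, for admissible $w$ and $s\in\R$, the limit
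\begin{equation}\label{eq:cw}
 c_w(s):=\lim_{k\to\infty}\sum_{|u|=k}|G(wu)|^s\,\hat q(wu)^{-\beta(s)}
\end{equation}
exists and is positive and finite. The symbol $\sim$ means that the quotient of the two sides tends to $1$.

\begin{thm}[Counting by length]\label{thm:length}
Let $w$ be admissible and let $N_w(\e)$ be the number of steps in $\Delta(w)$ of length at least $\e$. Then
\[
 N_w(\e)\sim\frac{c_w(D)}{D\int\xi\dd\mu_D}\,\e^{-D}\qquad\text{as }\e\to0 .
\]
\end{thm}

\begin{thm}[Counting by period]\label{thm:period}
Let $w$ be admissible and $s\ne D$. Let $M_w(s,Q)$ be the sum of $|T_{p/q}|^s$ over the steps in $\Delta(w)$ with $q\le Q$ if $s<D$, and with $q>Q$ if $s>D$. Then
\[
 M_w(s,Q)\sim\frac{c_w(s)}{|\beta(s)|\int\tau\dd\mu_s}\,Q^{\beta(s)}\qquad\text{as }Q\to\infty .
\]
\end{thm}

\begin{cor}\label{cor:mink}
For admissible $w$ the set $\Omega_w$ is Minkowski measurable of dimension $D$, with
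\[
 \mathcal M(\Omega_w)=\frac{2^{1-D}c_w(D)}{D(1-D)\int\xi\dd\mu_D}.
\]
The total length of the steps in $\Delta(w)$ shorter than $\e$ is $\sim D\,2^{D-1}\mathcal M(\Omega_w)\,\e^{1-D}$.
\end{cor}

\begin{cor}\label{cor:mean}
Put $\delta:=2-\beta(1)\in(2,4)$. For admissible $w$, the mean length of the steps in $\Delta(w)$ with $Q<q\le2Q$ is asymptotic to a positive multiple of $Q^{-\delta}$. Moreover $D\le2/\delta$, and equality is possible only if $D=2/3$.
\end{cor}

\section{Applications and examples}\label{sec:appl}

\subsection{Arnold's family}
Let $f_t=f_0+t$, where $f_0(0)=0$ and $f_0'$ is the multiple of $\sin^{\ell-1}\pi x$ with mean $1$. For $\ell=3$ this is \eqref{eq:arnold}. The Schwarzian derivative is negative, because $(f_0')^{-1/2}$ has positive second derivative off $\mathbb Z$. So the empty word is admissible, and the two limits of the introduction are given by Thm.~\ref{thm:length} and by Thm.~\ref{thm:period} with $s=1$. The numerical values $D\approx0.870$ and $2/\delta\approx0.873$ are close. By Cor.~\ref{cor:mean} the two numbers cannot be equal if the numerical value of $D$ is even roughly correct.

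\subsection{Farey fractions}
For $s=0$ and $w=\varnothing$, Thm.~\ref{thm:period} counts fractions, which gives a check on the constant. Here $\mu_0$ is the Gauss measure, $\int\tau\dd\mu_0=\pi^2/(12\log2)$ and $c_\varnothing(0)=1/(2\log 2)$. We recover the classical count $3Q^2/\pi^2$ of reduced fractions in $(0,1)$ with denominator at most $Q$.

\section{Preliminaries for the proofs}\label{sec:prelim}

The constants $C,c>0$ and $\lambda\in(0,1)$ may change from line to line. They depend on the families under consideration and, where it occurs, on $s$, but never on parameters, digits or levels. We write $A\asymp B$ for $cB\le A\le CB$, and $1+O(\epsilon)$ for a positive factor whose logarithm is $O(\epsilon)$.

\subsection{Thermodynamic formalism and renewal theorem}
For a summable H\"older function $\varphi$ put $\mathcal L_\varphi\kappa(x):=\sum_a\ee^{\varphi(ax)}\kappa(ax)$. By \cite[Ch.~2]{MU03} there are a probability measure $\nu_\varphi$ and an eigenfunction $h_\varphi\asymp1$ of $\mathcal L_\varphi$ such that
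\begin{equation}\label{eq:rpf}
 \ee^{-kP(\varphi)}\mathcal L_\varphi^k\kappa\longrightarrow\nu_\varphi(\kappa)\,h_\varphi
\end{equation}
uniformly for every bounded H\"older $\kappa$. The invariant Gibbs state is $h_\varphi\nu_\varphi$. On a finite-dimensional space of H\"older functions the pressure is convex, and it is real-analytic in the interior of the set of summable functions.

\begin{thm}[\cite{KK17a}, see {\cite[Thm.~5.5]{KK17b}}]\label{thm:renewal}
Let $\zeta\ge0$ be H\"older and non-lattice with $S_k\zeta\ge ck-C$. Let $\varphi$ be H\"older with $|\varphi|\le C(1+\zeta)$. Suppose that $P(\varphi-\alpha\zeta)=0$ for some $\alpha\ne0$, and that $\varphi-\alpha'\zeta$ is summable for all $\alpha'$ near $\alpha$. Let $h,\nu$ belong to $\varphi-\alpha\zeta$, and put $\chi:=\int\zeta h\dd\nu$. For a bounded H\"older function $\kappa\ge0$, $\kappa\not\equiv0$, let
\[
 \mathcal N(z,x):=\sum\kappa(y)\,\ee^{S_k\varphi(y)},
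\]
summed over all $k\ge0$ and $y\in\sigma^{-k}x$ with $S_k\zeta(y)\le z$ if $\alpha>0$, and with $S_k\zeta(y)>z$ if $\alpha<0$. Then
\[
 \mathcal N(z,x)\sim\frac{h(x)\nu(\kappa)}{|\alpha|\chi}\,\ee^{\alpha z}\qquad\text{as }z\to\infty .
\]
\end{thm}

This is the case of the cited theorem in which the test function is the indicator of a half-line. The growth conditions assumed there follow from
\begin{equation}\label{eq:bound}
 \ee^{-\alpha z}\mathcal N(z,x)\le C\|\kappa\|_\infty\min(1,\ee^{|\alpha|z}).
\end{equation}
To see \eqref{eq:bound}, consider the Markov chain that moves from $x$ to $ax$ with probability $\ee^{(\varphi-\alpha\zeta)(ax)}h(ax)/h(x)$. Along any path at most $C$ of the sums $S_k\zeta$ lie in a given interval $[j,j+1)$. Hence the pairs $(k,y)$ with $S_k\zeta(y)\in[j,j+1)$ have total weight $\sum\ee^{S_k\varphi(y)}\le C\ee^{\alpha j}$, and there are none for $j<0$. Now sum over $j$.

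\subsection{Renormalisation}\label{sec:renorm}
Let $t$ be an irrational parameter, $f=f_t$ and $\rho(t)=[a_1,a_2,\dots]$, with convergents $p_n/q_n$, where $q_{-1}=p_0=0$ and $p_{-1}=q_0=1$. By Yoccoz \cite{Yoc84}, $f$ is topologically conjugate to the translation by $\rho(t)$. Put
\[
 F_n:=f^{q_n}-p_n,\qquad x_n:=F_n(0),\qquad \eta_n(y):=F_n(x_{n-1}y)/x_{n-1}.
\]
The maps $F_n$ commute, $F_{n+1}=F_n^{a_{n+1}}\circ F_{n-1}$, and $x_n$ has sign $(-1)^n$. Let $I_n$ be the interval between $0$ and $x_n$, and $J_n:=I_{n-1}\cup I_n$. The first return map $R_n$ to $J_n$ is $F_n$ on $I_{n-1}$ and $F_{n-1}$ on $I_n$. The intervals $f^i(I_{n-1})$, $0\le i<q_n$, and $f^i(I_n)$, $0\le i<q_{n-1}$, are the \emph{atoms} of a partition $\mathcal P_n$ of the circle. With $a=a_{n+1}$ we write
\[
 B_j:=[\eta_n^{j+1}(1),\eta_n^j(1)],\qquad j^*:=1+\min(j,a-j)\qquad(0\le j\le a).
\]
Thus $x_{n-1}B_j=F_n^jF_{n-1}(I_n)$, and $J_n$ is the union of $J_{n+1}$ and these intervals for $j<a$.

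The following facts are the real bounds of Herman and \'Swi\k{a}tek, their consequences by the Koebe principle, and Yoccoz's lemma on almost parabolic maps; see \cite[Secs.~3, 4 and appendices]{dFdM99} and \cite{GS96}. The constants are uniform in $t$, since the family is compact.
\begin{enumerate}[label=(R\arabic*),leftmargin=*]
\item For $n\ge1$ adjacent atoms of $\mathcal P_n$ have comparable lengths, and $|I_0|\asymp1$. An atom of $\mathcal P_{n+k}$ is at most $C\lambda^k$ times as long as the atom of $\mathcal P_n$ containing it.
\item There is $\theta>0$ with the following property for $n\ge1$. Let $\hat I_{n-1}$ be the $\theta|I_{n-1}|$-neighbourhood of $I_{n-1}$, and $U_n$ the $\theta|I_{n-1}|$-neighbourhood of $F_n(\hat I_{n-1})$. Then $F_n'\le C$ on $\hat I_{n-1}$. For $1\le i\le q_n$ the inverse $\psi_i$ of $f^{q_n-i}-p_n$ is a diffeomorphism on $U_n$, and there $|\psi_i''/\psi_i'|\le C/|I_{n-1}|$.
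\item For $n\ge n_0$ we have $|B_j|\asymp(j^*)^{-2}$. If the family has negative Schwarzian derivative, this holds for all $n\ge0$.
\item For $n\ge n_0$ the maps $\eta_n$ are bounded in $C^3[0,1]$, and $\eta_n'(y)\asymp y^{\ell-1}$ on $[0,1]$.
\end{enumerate}
We note two consequences. Since $f^i=\psi_i\circ F_n$ and $I_n\subset F_n(I_{n-1})\subset J_n$,
\begin{equation}\label{eq:psi}
 \psi_i'\asymp\frac{|f^i(I_{n-1})|}{|I_{n-1}|}\ \text{ on }U_n,\qquad
 (f^i)'\le C\frac{|f^i(I_{n-1})|}{|I_{n-1}|}\ \text{ on }\hat I_{n-1}.
\end{equation}
If (R3) holds at a level $n\ge1$, then (R2) at level $n+1$ gives
\begin{equation}\label{eq:deriv}
 (\eta_n^{a-j})'\asymp(j^*)^2\quad\text{on }B_j .
\end{equation}

Let $\wt t$ be an irrational parameter of a second critical family, possibly the same one, and mark its objects by a tilde. Suppose that $a_{m+i}=\wt a_{\wt m+i}$ for all $i\ge1$, where $m,\wt m\ge n_0$. We then say that $t$ and $\wt t$ are \emph{matched from level $m$}, and we renumber the levels of $\wt t$ so that $\wt m=m$.
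\begin{enumerate}[label=(R\arabic*),leftmargin=*,start=5]
\item If $t,\wt t$ are matched from level $m$, then $\|\eta_n-\wt\eta_n\|_{C^2[0,1]}\le C\lambda^{n-m}$ for $n\ge m$.
\end{enumerate}
This is the deep input. By the complex bounds \cite[Thm.~3.8 and the following remark]{KY06}, $n_0$ can be chosen so that all renormalisations of order at least $n_0$, for all irrational parameters of the family, lie in one $C^\omega$-compact set of commuting pairs. Renormalisations of two analytic pairs with the same irrational rotation number and the same odd order approach each other exponentially in every $C^r$ metric, with constants that are uniform on $C^\omega$-compact sets. The latter theorem is due to de Faria--de Melo \cite{dFdM00} and Khmelev--Yampolsky \cite{KY06}; it is stated in this form in \cite[Thm.~2.8]{GMdM18}.

\subsection{Parabolic implosion}
We need the real case of Lavaurs' theorem.

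\begin{thm}[\cite{Lav89}, see also \cite{Dou94,Shi00}]\label{thm:lavaurs}
Let $(\Gamma_t)$ be a real-analytic family of increasing homeomorphisms of $\R$. Suppose that $\Gamma_{t_\infty}$ has a fixed point $x_*$ at which its derivative is $1$, and its second derivative and $\partial_t\Gamma_t$ are non-zero. Let $\mathcal B^{\rm att}$ and $\mathcal B^{\rm rep}$ be the maximal open intervals without fixed points on the attracting and the repelling side of $x_*$. There are $c_0\ne0$ and homeomorphisms $\Phi\colon\mathcal B^{\rm att}\to\R$ and $\Psi\colon\R\to\mathcal B^{\rm rep}$, conjugating $\Gamma_{t_\infty}$ with the translation by $1$, such that
\[
 \Gamma^a_{t_\infty+c_0(a+\vartheta)^{-2}}(x)\longrightarrow\Psi(\Phi(x)-\vartheta)\qquad\text{as }a\to\infty,
\]
locally uniformly in $(x,\vartheta)\in\mathcal B^{\rm att}\times\R$. The sign of $c_0$ is that of the perturbations which destroy the fixed point.
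\end{thm}

\section{Proofs}\label{sec:proofs}

\subsection{Estimates in phase space}
The three lemmas of this section are a version of the rigidity argument of Khanin and Teplinsky \cite{KT07}. We give proofs because we need constants that are uniform over all matched parameters.

\begin{lem}\label{lem:shape}
Let $n\ge n_0$, $\eta=\eta_n$, $a=a_{n+1}$ and $\phi(y):=y-\eta(y)$. Then $\phi\asymp(j^*)^{-2}$ on $B_j$ for $j<a$. If $a$ is large, then $\phi$ attains its minimum $\phi_*\asymp a^{-2}$ on $[0,1]$ at a point $y_*$ which lies between $B_{a-1}$ and $B_0$, at distance at least $c$ from both. Moreover,
\[
 |y-y_*|\le C/j^*\ \text{ on }B_j\ (j<a),\qquad
 \phi(y)\ge c(y-y_*)^2\ \text{ on }[0,1],
\]
and $b:=\phi''(y_*)/2\asymp1$.
\end{lem}

\begin{proof}
Let $y\in B_j$ with $j<a$. The point $\eta^{j+1}(1)$ divides $[\eta(y),y]$ into one part of $B_j$ and the $\eta$-image of the other part. Since $\eta^a(1)=x_{n+1}/x_{n-1}\ge c$, we have $\eta'\asymp1$ on $B_j$, and so $\phi(y)\asymp|B_j|$. On $[0,\eta^a(1)]$ we have $\phi\ge|\eta^{a+1}(1)|\ge|I_{n+2}|/|I_{n-1}|\ge c$. Hence, for large $a$, the minimum is $\asymp a^{-2}$ and is attained in some $B_j$ with $j^*\asymp a$. The intervals $B_1$ and $B_{a-2}$ separate $y_*$ from $B_0$ and $B_{a-1}$. Adding lengths gives $|y-y_*|\le C/j^*$ on $B_j$, and the quadratic lower bound follows. Taylor's formula at $y=y_*+a^{-1/2}$ now gives $b\ge c-O(a^{-1/2})$.
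\end{proof}

\begin{lem}\label{lem:transit}
Let $\eta,\wt\eta$ be two maps as in Lem.~\ref{lem:shape} with the same $a$. Let $y_j=\eta^j(y_0)$ and $\wt y_j=\wt\eta^{\,j}(\wt y_0)$, where $y_0\in B_0$ and $\wt y_0\in\wt B_0$. Suppose that $\|\eta-\wt\eta\|_{C^2}$, $|y_0-\wt y_0|$ and $|y_a-\wt y_a|$ are at most $\epsilon$. Then for $0\le j\le a$
\[
 |y_j-\wt y_j|\le C\epsilon^{1/10},\qquad
 (\wt\eta^{\,a-j})'(\wt y_j)=(\eta^{a-j})'(y_j)\,\bigl(1+O(\epsilon^{1/10})\bigr).
\]
\end{lem}

\begin{proof}
By \eqref{eq:deriv} we may assume that $\epsilon$ is small. Put $M:=\lceil\epsilon^{-1/5}\rceil$ and $e_j:=|y_j-\wt y_j|$. For $j<a$ the points $y_j,\wt y_j$ lie in an interval $[c,1]$ on which $\log\eta'$ is Lipschitz. Hence
\[
 e_{j+1}\le\eta'(y_j)\,\ee^{Ce_j}e_j+\epsilon,\qquad
 e_j\le\eta'(y_j)^{-1}\ee^{C(e_{j+1}+\epsilon)}(e_{j+1}+\epsilon).
\]
By \eqref{eq:deriv}, a product of consecutive factors $\eta'(y_i)$, taken among the first $M$ or among the last $M$ steps, lies between $cM^{-2}$ and $CM^2$. Induction from either end gives $e_j\le CM^3\epsilon$ for $j\le M$ and for $j\ge a-M$. These steps therefore contribute $O(M^4\epsilon)$ to the difference of the logarithmic derivatives. This finishes the proof if $a\le2M$.

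Let $a>2M$. Put $d_j:=y_j-y_{j+1}$ and $\varpi:=\sqrt{b\phi_*}\asymp1/a$, and define $\vartheta_j\in(0,\pi)$ by $y_j-y_*=\sqrt{\phi_*/b}\,\cot\vartheta_j$. For $j\le a-2$ and $y\in[y_{j+1},y_j]$, Lem.~\ref{lem:shape} gives $|\phi'(y)|\le C/j^*$ and
\[
 d_j=\phi(y)\bigl(1+O(1/j^*)\bigr)=\bigl(\phi_*+b(y-y_*)^2\bigr)\bigl(1+O(1/j^*)\bigr).
\]
Consequently
\[
 \vartheta_{j+1}-\vartheta_j=\varpi\int_{y_{j+1}}^{y_j}\frac{\mathrm dy}{\phi_*+b(y-y_*)^2}=\varpi\bigl(1+O(1/j^*)\bigr).
\]
Also $\vartheta_0$ and $\pi-\vartheta_{a-1}$ are $O(\varpi)$. Summation gives $\pi=\varpi(a+O(\log a))$. For $M\le j\le a/2$ it gives $\vartheta_j=\varpi(j+O(\log j))$, and the symmetric formula holds for $\pi-\vartheta_j$ when $a/2\le j\le a-M$. Since $\phi_*+b(y_j-y_*)^2=\varpi^2/(b\sin^2\vartheta_j)$, we obtain
\[
 d_j=\frac{\pi^2}{b\,a^2\sin^2(\pi j/a)}\bigl(1+O(M^{-1/2})\bigr)\qquad(M\le j\le a-M),
\]
and likewise for $\wt d_j$. Next, $c(\wt y_*-y_*)^2\le\phi(\wt y_*)\le\wt\phi_*+\epsilon\le CM^{-2}$. Therefore $|b-\wt b|\le C/M$, and in the range $M\le j\le a-M$ we have $e_j\le C/M$ and $\wt d_j=d_j(1+O(M^{-1/2}))$. Finally, the sum of the $d_i$ over this range is $O(1/M)$. This bounds the distortion of $\eta^{a-M-j}$ on $[y_{j+1},y_j]$, so that
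\[
 (\eta^{a-M-j})'(y_j)=\frac{d_{a-M}}{d_j}\bigl(1+O(1/M)\bigr),
\]
and likewise for $\wt\eta$. Together with the estimates at the two ends this proves the lemma.
\end{proof}

Let $t,\wt t$ be matched from level $m$. The numbers $q_n\rho-p_n$, $n\ge m-1$, are proportional for the two maps. Conjugating both maps to translations, we obtain a homeomorphism $h$ of $\R$ with $h(0)=0$ and
\begin{equation}\label{eq:conj}
 h\circ F_n=\wt F_n\circ h\qquad(n\ge m-1).
\end{equation}
It may reverse orientation. Put $\varsigma_n:=\wt x_{n-1}/x_{n-1}$.

\begin{lem}\label{lem:affine}
For $n>m$ all difference quotients of $h$ on $J_n$ equal $\varsigma_n(1+O(\lambda^{n-m}))$.
\end{lem}

\begin{proof}
Put $h_n(y):=h(x_{n-1}y)/\wt x_{n-1}$, and let $E_n$ be the maximum of $|h_n(y)-y|$ over $x_{n-1}y\in J_n$. We first show that $E_n\le C\lambda^{n-m}$.

The maps $P_j(z):=F_n^jF_{n-1}(x_nz)/x_{n-1}$ from $[0,1]$ onto $B_j$ are uniformly Lipschitz, and $h_n\circ P_j=\wt P_j\circ h_{n+1}$. The maps $P_0$ and $P_a$ are rescaled restrictions of $\eta_{n-1}$ and $\eta_{n+1}$, and the scaling factors are determined by the numbers $\eta_i(0)=x_i/x_{i-1}$. So (R5) and Lem.~\ref{lem:transit} give $|P_j-\wt P_j|\le C\lambda^{n-m}$ for all $j$.

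Let $E_{n,k}$ be the maximum of $|h_n(y)-y|$ over those $y$ for which $x_{n-1}y\in J_n$ is an endpoint of an atom of $\mathcal P_{n+k}$. Such a $y$ is of the form $\eta_n(0)z$ or $P_j(z)$, where $x_nz\in J_{n+1}$ is again such an endpoint. Hence $E_{n,k}\le CE_{n+1,k-1}+C\lambda^{n-m}$ for $k\ge1$. As $E_{n,0}\le C\lambda^{n-m}$, we get $E_{n,k}\le C^{k+1}\lambda^{n-m}$. By monotonicity and (R1), $E_n\le E_{n,k}+C\lambda^k$. Taking for $k$ a small fixed fraction of $n-m$ proves the claim, with a larger $\lambda$.

The first entry map $L_i\colon J_i\to J_{i+1}$ is the identity on $J_{i+1}$ and $F_i^{a_{i+1}-j}$ on $x_{i-1}B_j$. Applying Lem.~\ref{lem:transit} to an orbit and its image under $h_i$ gives $\wt L_i'\circ h=L_i'\,(1+O(\lambda^{i-m}))$. So the first entry map $L=L_{k-1}\circ\cdots\circ L_n$ from $J_n$ to $J_k$ satisfies
\[
 \wt L'\circ h=L'\,\bigl(1+O(\lambda^{n-m})\bigr)
\]
inside each atom $A\subset J_n$ of $\mathcal P_k$. It maps $A$ onto one of the intervals $I_{k-1}$, $I_k$, $F_k(I_{k-1})$, $F_{k-1}(I_k)$. Call this interval $A'$; its length is $\asymp|I_{k-1}|$. By (R2), the inverse $\psi\colon A'\to A$ satisfies $|\psi''/\psi'|\le C/|I_{k-1}|$, and the corresponding bound holds for $\wt\psi\colon h(A')\to h(A)$.

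The affine map $\mathsf a\colon A'\to h(A')$ which agrees with $h$ at the ends has slope $\varsigma_k(1+O(E_k))$. It differs from $h$ by $O(E_k|\wt I_{k-1}|)$. Thus
\[
 |h(A)|=\int_{A'}\wt\psi'(\mathsf a(x))\,|\mathsf a'|\dd x=|\varsigma_k|\,|A|\,\bigl(1+O(\lambda^{n-m})\bigr).
\]
By (R5) at $y=0$ we have $\varsigma_k=\varsigma_n(1+O(\lambda^{n-m}))$. The lemma follows as $k\to\infty$, since the atoms shrink to points.
\end{proof}

\subsection{Derivatives with respect to the parameter}
For any parameter $t'$ write $F_{n,t'}:=f_{t'}^{q_n}-p_n$, where $p_n,q_n$ are those of the irrational parameter $t$. Put $Z_n:=\sum_{0\le i<q_n}|f^i(I_{n-1})|^{-1}$ and
\begin{equation}\label{eq:W}
 W_n(x):=\partial_{t'}F_{n,t'}(x)\big|_{t'=t}=\sum_{i=1}^{q_n}\dot f(f^{i-1}x)\,(f^{q_n-i})'(f^ix).
\end{equation}
The comparison of $W_n$ with $Z_n$ and the cubic law in Lem.~\ref{lem:size} go back to \cite{GS96}.

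\begin{lem}\label{lem:Z}
Let $n\ge1$. On $\hat I_{n-1}$ the terms of \eqref{eq:W} are positive, their logarithms are $C/|I_{n-1}|$-Lipschitz, and $W_n\asymp|I_{n-1}|Z_n$. Moreover $Z_{n+k}\ge c\lambda^{-k}Z_n$. If (R3) holds at a level $n\ge0$, then $Z_{n+1}\asymp a_{n+1}^3Z_n$.
\end{lem}

\begin{proof}
The $i$-th term is $\dot f(f^{i-1}x)/\psi_i'(F_nx)$, so the first assertions follow from (R2) and \eqref{eq:psi}. The atom $f^i(I_{n-1})$ contains $f^{i+q_{n-1}}(I_n)$, which occurs in $Z_{n+1}$. Repeating this and using (R1) gives the growth of $Z_n$.

For $n=0$ we have $Z_0=1$, and the last assertion is immediate from (R3). For $n\ge1$, $x\in I_n$, $a=a_{n+1}$ and $z_j=F_n^jF_{n-1}(x)$, the chain rule gives
\begin{equation}\label{eq:rec}
 W_{n+1}(x)=(F_n^a)'(z_0)\,W_{n-1}(x)+\sum_{j=1}^a(F_n^{a-j})'(z_j)\,W_n(z_{j-1}).
\end{equation}
By \eqref{eq:deriv} the first term is $\asymp|I_n|Z_{n-1}\le C|I_n|Z_n$, and the sum is $\asymp a^3|I_n|Z_n$.
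\end{proof}

\begin{lem}\label{lem:lin}
Let $n\ge1$, $x\in\hat I_{n-1}$ and $t'=t+r\in[0,1]$.
\begin{enumerate}[label=(\roman*)]
\item If $F_{n,t'}(x)\in U_n$, then $|F_{n,t'}(x)-F_n(x)|\asymp|r|\,|I_{n-1}|Z_n$.
\item If $|r|Z_n\le c$, then $F_{n,t'}(x)-F_n(x)=rW_n(x)\,(1+O(|r|Z_n))$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $z_i:=f_{t'}^i(x)$ and $e_i:=f^{q_n-i}(z_i)-p_n$. The $e_i$ move monotonically from $e_0=F_n(x)$ to $e_{q_n}=F_{n,t'}(x)$. In case (i) they all lie in $U_n$, and
\[
 \psi_i(e_i)-\psi_i(e_{i-1})=f_{t'}(z_{i-1})-f(z_{i-1})=r\,\dot f(z_{i-1})\,(1+O(|r|)).
\]
By \eqref{eq:psi}, adding the increments $e_i-e_{i-1}$ gives (i).

By (i) and continuity in $r$, the point $F_{n,t'}(x)$ cannot reach the boundary of $U_n$ while $|r|Z_n\le c$. Then $|e_i-e_0|\le C|r||I_{n-1}|Z_n$ for all $i$. So $\psi_i'=\psi_i'(e_0)(1+O(|r|Z_n))$ between $e_{i-1}$ and $e_i$, and $|z_i-f^ix|=|\psi_i(e_i)-\psi_i(e_0)|\le C|r|Z_n$. As $Z_n\ge1$, the increment $e_i-e_{i-1}$ equals $r(1+O(|r|Z_n))$ times the $i$-th term of \eqref{eq:W}. This proves (ii).
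\end{proof}

\begin{lem}\label{lem:size}
Let $w$ be admissible. For every irrational $t\in\Delta(w)$ we have $|\Delta(w)|\asymp1/Z_{|w|}$. Moreover, for all $a\in\N$ and all words $u$,
\[
 |G(wa)|\asymp|\Delta(wa)|\asymp a^{-3}|\Delta(w)|,\qquad|\Delta(wu)|\le C\lambda^{|u|}|\Delta(w)| .
\]
\end{lem}

\begin{proof}
Let $v$ be any word of length $n\ge1$. Let $t',t''$ be the centres of the steps with rotation numbers $[v]=p_n/q_n$ and $[v,1]$. They bound an interval $\Delta^*(v)\supset\Delta(v)$. Let $t\in\Delta(v)$ be irrational and suppose that $n$ is even, so that $t'<t<t''$; the odd case is symmetric.

Since $F_{n,t'}(0)=0\in F_n(I_{n-1})$, Lem.~\ref{lem:lin}(i) gives $t-t'\asymp1/Z_n$. Further,
\[
 F_n(x_{n-1})\le F_{n,t''}(x_{n-1})\le F_{n,t''}(F_{n-1,t''}(0))=0 .
\]
So the same lemma applies at $x_{n-1}$ and gives $t''-t\le C/Z_n$. Thus
\[
 |\Delta^*(v)|\asymp|t-t'|\asymp1/Z_n\quad\text{for all irrational }t\in\Delta(v).
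\]
In particular, up to bounded factors $Z_n$ takes a single value $Z(v)$ on $\Delta(v)$. Put $Z(\varnothing):=1$. By Lem.~\ref{lem:Z}, $Z(wa)\asymp a^3Z(w)$.

The step $G(wa)$ lies in $\Delta^*(wa)\cup\Delta^*(w,a+1)$, and it contains the interval between its centre and $\Delta(w,a+1)$. Hence $|G(wa)|\asymp1/Z(wa)$. Since $G(w1)\subset\Delta(w)$, and $\Delta(w)\subset\Delta^*(w)$ for $w\neq\varnothing$, we get $|\Delta(w)|\asymp1/Z(w)$. The remaining claims follow from Lem.~\ref{lem:Z}.
\end{proof}

We next show that renormalisation forgets the direction of a monotone perturbation. From now on $J_n$ is regarded as the disjoint union of its two \emph{components} $I_{n-1}$ and $I_n$. Let $V_n$ be $W_n$ on $I_{n-1}$ and $W_{n-1}$ on $I_n$; this is the derivative of $R_n$ with respect to the parameter. For $k\ge n$, on each component of $J_k$ we have $R_k=R_n^l$ for some $l$, and
\begin{equation}\label{eq:V}
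 V_k(x)=\sum_{j<l}c_j(x)\,V_n(R_n^jx),\qquad c_j(x):=(R_n^{l-1-j})'(R_n^{j+1}x)>0 .
\end{equation}
At endpoints these expressions are defined by continuity. The $j$-th term of \eqref{eq:V} is a partial sum of \eqref{eq:W} for $W_k$ or $W_{k-1}$. Divide it by $V_k(x)$ and call the result $\pi_j(x)$. For a function $\gamma$ on $J_n$ define the average
\[
 Q_{n,k}\gamma(x):=\sum_{j<l}\pi_j(x)\,\gamma(R_n^jx)\qquad(x\in J_k).
\]
Then $Q_{n,k'}=Q_{k,k'}Q_{n,k}$. Let $\osc\gamma:=\sup\gamma-\inf\gamma$, and let $\|\gamma\|_n$ be $|I_{n-1}|$ times the larger of the Lipschitz constants of $\gamma$ on the two components.

\begin{lem}\label{lem:forget}
For $k\ge n>n_0$ we have $\osc Q_{n,k}\gamma\le C\lambda^{k-n}(\osc\gamma+\|\gamma\|_n)$.
\end{lem}

\begin{proof}
We use a standard argument of Doeblin--Fortet type. Let $k>n$. By Lem.~\ref{lem:Z}, $\log\pi_j$ is $C/|I_{k-1}|$-Lipschitz on each component of $J_k$. The intervals $R_n^j(I_{k-1})$ and $R_n^j(I_k)$, $j<l$, are contained in atoms of $\mathcal P_k$ and $\mathcal P_{k-1}$ inside $J_n$. So \eqref{eq:psi} and (R1) give $(R_n^j)'\le C\lambda^{k-n}|I_{n-1}|/|I_{k-1}|$. For $x,x'$ in the same component write
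\[
 Q_{n,k}\gamma(x)-Q_{n,k}\gamma(x')
 =\sum_j\bigl(\pi_j(x)-\pi_j(x')\bigr)\gamma(R_n^jx)+\sum_j\pi_j(x')\bigl(\gamma(R_n^jx)-\gamma(R_n^jx')\bigr).
\]
The $\pi_j$ add up to $1$, and $\pi_j(x)\ge c\,\pi_j(x')$. Hence
\begin{align}
 \|Q_{n,k}\gamma\|_k&\le C_1\osc\gamma+C\lambda^{k-n}\|\gamma\|_n,\label{eq:LY}\\
 \osc\bigl(Q_{n,k}\gamma|_{I_{k-1}}\bigr)&\le(1-c)\osc\gamma+C\lambda^{k-n}\|\gamma\|_n.\notag
\end{align}
By \eqref{eq:rec} and the estimate following it, at every point of $J_{k+1}$ the average $Q_{k,k+1}$ gives weight at least $c$ to $I_{k-1}$. The remaining weight falls on values between $\inf\gamma$ and $\sup\gamma$. So, for some $c_1>0$,
\begin{equation}\label{eq:Doeblin}
 \osc Q_{n,k+1}\gamma\le(1-c_1)\osc\gamma+C\lambda^{k-n}\|\gamma\|_n .
\end{equation}
By \eqref{eq:LY} and \eqref{eq:Doeblin}, for a large fixed $i$ the operator $Q_{n,n+i}$ contracts the seminorm $\osc+\frac{c_1}{2C_1}\|\cdot\|$ by the factor $1-c_1/2$. Iterate, and note that averaging never increases the oscillation.
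\end{proof}

\subsection{Comparison of two staircases}
The next lemma lets us avoid all estimates at rational parameters. A related use of order appears in \cite{GMdM18}.

\begin{lem}\label{lem:order}
Let $t,\wt t$ be matched from level $m$, and let $k\ge m$. Let $\Theta$ be a homeomorphism of $\R$ with $\Theta(0)=0$ such that $\Theta(x_{k-1})$ has the sign of $\wt x_{k-1}$. Then the functions
\[
 \wt F_k\circ\Theta-\Theta\circ F_k\ \text{ on }I_{k-1},\qquad
 \wt F_{k-1}\circ\Theta-\Theta\circ F_{k-1}\ \text{ on }I_k
\]
are neither both positive everywhere nor both negative everywhere.
\end{lem}

\begin{proof}
Suppose otherwise. After reflections we may assume that $\Theta$ is increasing and that both functions are at least $\epsilon>0$. Let $(z_i)$ and $(\wt z_i)$ be the orbits of $0$ under $R_k$ and $\wt R_k$, where the first step is taken with $F_k$ and $\wt F_k$. By \eqref{eq:conj}, $z_i$ and $\wt z_i$ have the same sign, so the two orbits use corresponding branches. The branches are increasing on $\R$. By induction, $\wt z_i\ge\Theta(z_i)+\epsilon$ for $i\ge1$. But $(z_i)$ is dense in $J_k$, so some $z_i<0$ has $\Theta(z_i)>-\epsilon$. Then $\wt z_i>0$, a contradiction.
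\end{proof}

\begin{prop}\label{prop:copy}
Given two critical families, there is $N_0$ with the following property. Let $N\ge N_0$, and let $w,\wt w$ be words of length at least $n_0+N$ whose last $N$ letters agree. Then for all $\omega\ne\omega'$ in $\Sigma$
\[
 \frac{|\wt t(\wt w\omega)-\wt t(\wt w\omega')|}{|t(w\omega)-t(w\omega')|}
 =\frac{|\wt\Delta(\wt w)|}{|\Delta(w)|}\,\bigl(1+O(\lambda^N)\bigr).
\]
\end{prop}

\begin{proof}
Fix $\omega$. The parameters $t=t(w\omega)$ and $\wt t=\wt t(\wt w\omega)$ are matched from level $m:=|w|-N$. Let $h$ be as in \eqref{eq:conj}, and put
\[
 n:=m+\lfloor N/3\rfloor,\qquad k:=m+\lfloor2N/3\rfloor,\qquad\epsilon:=\lambda^N .
\]
As before, $\lambda$ may be enlarged during the proof.

\emph{Step 1: there is $K>0$ with $\wt V_k\circ h=KV_k\,(1+O(\epsilon))$ on $J_k$.}
Let $\gamma:=(\wt V_n\circ h)/V_n$ and $\gamma_0:=|\wt I_{n-1}|\wt Z_n/(|I_{n-1}|Z_n)$. As $a_n=\wt a_n$, Lem.~\ref{lem:Z} gives $\gamma\asymp\gamma_0$ on both components. By Lems.~\ref{lem:affine} and \ref{lem:Z}, $\|\gamma\|_n\le C\gamma_0$. So Lem.~\ref{lem:forget} gives $Q_{n,k}\gamma=K(1+O(\epsilon))$ for a constant $K\asymp\gamma_0$.

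The map $h$ conjugates the iterates of $R_n$ to those of $\wt R_n$. Comparing difference quotients by means of Lem.~\ref{lem:affine}, we get $\wt c_j\circ h=c_j(1+O(\epsilon))$. Now \eqref{eq:V} for $\wt t$ yields
\[
 \wt V_k\circ h=V_k\cdot Q_{n,k}\gamma\cdot(1+O(\epsilon)),
\]
which proves the claim.

\emph{Step 2: comparison of the parameters.}
Let $t'=t(w\omega')=t+r$ and $\wt t'=\wt t(\wt w\omega')=\wt t+\wt r$. By Lems.~\ref{lem:size} and \ref{lem:Z}, the numbers $|r|Z_k$, $|r|Z_{k-1}$, $|\wt r|\wt Z_k$ and $|\wt r|\wt Z_{k-1}$ are $O(\epsilon)$. So Lem.~\ref{lem:lin}(ii) applies at the levels $k-1$ and $k$. In particular, the intervals $I_{k-1}$ and $I_k$ for $t'$ differ from those for $t$ by $O(\epsilon|I_{k-1}|)$. By the Lipschitz bound of Lem.~\ref{lem:Z}, the conclusion of Step 1 remains true on the intervals for $t'$.

Let $x$ lie in the interval $I_{k-1}$ for $t'$. For large $N$ the points $x$, $F_k(x)$ and $F_{k,t'}(x)$ lie in $J_n$. Hence Lems.~\ref{lem:affine} and \ref{lem:lin} and Step 1 give
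\begin{align*}
 h(F_{k,t'}(x))-h(F_k(x))&=\varsigma_n\,r\,W_k(x)\,(1+O(\epsilon)),\\
 \wt F_{k,\wt t'}(h(x))-\wt F_k(h(x))&=K\,\wt r\,W_k(x)\,(1+O(\epsilon)).
\end{align*}
Subtracting and using \eqref{eq:conj}, we find
\[
 \wt F_{k,\wt t'}(h(x))-h(F_{k,t'}(x))
 =W_k(x)\,\bigl(K\wt r\,(1+O(\epsilon))-\varsigma_nr\,(1+O(\epsilon))\bigr).
\]
The same holds with $k-1$ in place of $k$ on the interval $I_k$ for $t'$. The parameters $t'$ and $\wt t'$ are matched from level $m$. By Lem.~\ref{lem:order} with $\Theta=h$, these expressions cannot all have the same strict sign. This forces $K\wt r=\varsigma_nr\,(1+O(\epsilon))$.

Thus the quotient in the proposition equals $K(\omega)(1+O(\epsilon))$, where $K(\omega)$ does not depend on $\omega'$. The quotient is symmetric in $\omega$ and $\omega'$, so all its values agree up to $1+O(\epsilon)$. Letting $t$ and $t'$ tend to the two ends of $\Delta(w)$ identifies the common value.
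\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:scaling}]
The ends of $\Delta(wu)$ and $G(wu)$ are limits of irrational parameters in $\Delta(w)$. So, in the situation of Prop.~\ref{prop:copy}, and uniformly in $u\neq\varnothing$,
\begin{equation}\label{eq:ratios}
 \frac{|\wt\Delta(\wt wu)|}{|\wt\Delta(\wt w)|}=\frac{|\Delta(wu)|}{|\Delta(w)|}\bigl(1+O(\lambda^N)\bigr),\qquad
 \frac{|\wt G(\wt wu)|}{|\wt\Delta(\wt w)|}=\frac{|G(wu)|}{|\Delta(w)|}\bigl(1+O(\lambda^N)\bigr).
\end{equation}
Hence the sequences defining $\xi$ and $\log g$ are Cauchy, and their limits do not depend on the family. Moreover, the limits oscillate by $O(\lambda^n)$ on cylinders of large length $n$. By Lem.~\ref{lem:size}, $\xi=3\log y_1+O(1)$ and $g\asymp1$, which takes care of short cylinders. Clearly $\xi\ge0$.

Let $|w|=m\ge n_0+N_0$, and let $x\in\Sigma$ begin with $\overline w$. Take $\wt w=x_i\cdots x_1$ in \eqref{eq:ratios} and let $i\to\infty$. For $|u|=k\ge1$ and $y=\overline u\,x$ we obtain
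\begin{equation}\label{eq:key}
 \frac{|\Delta(wu)|}{|\Delta(w)|}=\ee^{-S_k\xi(y)}\bigl(1+O(\lambda^m)\bigr),\qquad
 \frac{|G(wu)|}{|\Delta(w)|}=g(y)\,\ee^{-S_k\xi(y)}\bigl(1+O(\lambda^m)\bigr).
\end{equation}
With Lem.~\ref{lem:size} this shows that $S_k\xi\ge ck-C$.

It remains to prove that $\xi$ is non-lattice. Fix a large $m$ and let $w=1^m$ be the word consisting of $m$ ones. As $a\to\infty$, the intervals $\Delta(wa)$ shrink to an end $t_\infty$ of $\Delta(w)$, where $\rho(t_\infty)=[w]$. As $\rho(t_\infty)\ne p_{m-1}/q_{m-1}$, we have $x_{m-1}(t_\infty)\ne0$, and we can pass to the limit in Lem.~\ref{lem:shape}. Therefore $\Gamma_t:=F_{m,t}$ satisfies the hypotheses of Thm.~\ref{thm:lavaurs} at a point $x_*\in I_{m-1}(t_\infty)$. At the parameter $t_\infty$ we have $F_{m-1}(I_m)\subset\mathcal B^{\rm att}$ and $0\in\mathcal B^{\rm rep}$.

Let $\omega\in\Sigma$ with $\omega_1=1$, and define $\vartheta_a>-a$ by $t(wa\omega)=t_\infty+c_0(a+\vartheta_a)^{-2}$. We claim that $\vartheta_a$ converges. The point $F_{m,t}^a(F_{m-1,t}(0))$ is monotone in $t$. For $t=t(wa\omega)$ it equals $x_{m+1}$, which by Lem.~\ref{lem:shape} lies between $0$ and $x_*$ and stays away from $x_*$. For $t=t_\infty+c_0(a+\vartheta)^{-2}$ it tends to $\Psi(\Phi(x_{m-1})-\vartheta)$. This limit is close to $x_*$ when $\vartheta$ is large, and lies beyond $0$ when $-\vartheta$ is large. So $(\vartheta_a)$ is bounded.

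Suppose that two subsequences have different limits $\vartheta$ and $\vartheta'$. Along the first,
\[
 F_{m+1}=F_m^a\circ F_{m-1}\longrightarrow\Psi(\Phi\circ F_{m-1,t_\infty}-\vartheta)
\]
uniformly near $I_m(t_\infty)$. Along the second the same holds with $\vartheta'$, and the two limit maps are strictly ordered. Along both, $F_m$ tends to $F_{m,t_\infty}$. The branches of $R_{m+2}$ are $F_{m+1}\circ F_m$ on $I_{m+1}$ and $F_{m+1}$ on $I_{m+2}$, and the intervals $F_m(I_{m+1})$ and $I_{m+2}$ lie in $I_m$. So, for parameters far out in the two subsequences, both branches are strictly ordered in the same sense. These parameters are matched from level $m+1$. This contradicts Lem.~\ref{lem:order} with $\Theta=\mathrm{id}$, and the claim is proved.

Apply the claim to $\omega=(1,1,\dots)$ and $\omega'=(1^m,3,1,1,\dots)$, and put $d_a:=|t(wa\omega)-t(wa\omega')|$. Then $a^3d_a$ converges. The limit is positive, since $d_a\ge|\Delta(wa1^m2)|$, which by Lem.~\ref{lem:size} is at least $a^{-3}$ times a positive constant depending on $m$. Hence $d_{a+1}/d_a\to1$.

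Let $\Lambda_a$ be the sum of $\xi$ over the periodic orbit of $(1^m,a,1^m,a,\dots)$. By \eqref{eq:key},
\[
 \Lambda_a=\log\frac{|\Delta(w)|}{|\Delta(wa1^m)|}+O(\lambda^m).
\]
Prop.~\ref{prop:copy}, applied to the words $wa1^m$ and $(w,a+1,1^m)$, now gives
\[
 \Lambda_{a+1}-\Lambda_a=\log(d_a/d_{a+1})+O(\lambda^m).
\]
Thus $\limsup_{a\to\infty}|\Lambda_{a+1}-\Lambda_a|\le C\lambda^m$, while $\Lambda_a\to\infty$. If all periodic sums lay in $b\mathbb Z$ for some $b>0$, then any $m$ with $C\lambda^m<b$ would give a contradiction.
\end{proof}

\subsection{Counting}

\begin{proof}[Proof of Prop.~\ref{prop:beta}]
We have $-s\xi-b\tau=-(3s+b)\log y_1+O(1)$, locally uniformly in $(s,b)$. So this function is summable exactly when $3s+b>1$, and its pressure tends to $\infty$ as $b\downarrow1-3s$. Both $S_k\xi$ and $S_k\tau$ are at least $ck-C$. Hence, where it is finite, the pressure has negative partial derivatives in $s$ and $b$, and it tends to $-\infty$ as $b\to\infty$. This gives existence and uniqueness of $\beta(s)>1-3s$. Analyticity and monotonicity follow from the implicit function theorem, and convexity from that of $P$.

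Since $\sum_{|u|=k}q(u)^{-2}\asymp1$, we have $\beta(0)=2$. The steps in $\Delta(w)$ are disjoint. So \eqref{eq:key} and $g\asymp1$ show that $\sum_k\mathcal L_{-\xi}^k1(x)<\infty$. By \eqref{eq:rpf}, $P(-\xi)<0$, that is, $\beta(1)<0$. As $\beta(1/3)>0$, the zero $D$ lies in $(1/3,1)$.
\end{proof}

\begin{proof}[Proof of Thms.~\ref{thm:length} and \ref{thm:period}]
Following \cite{KK17b}, we freeze $m$ letters, apply the renewal theorem, and then let $m\to\infty$. Attach to each step $G(v)$ a weight $A(v)$ and a size $X(v)$ as follows.
\[
\begin{array}{lllllll}
\text{Thm.~\ref{thm:length}:}&A=1,&X=1/|G|,&\varphi=0,&\zeta=\xi,&\alpha=D,&s=D;\\[2pt]
\text{Thm.~\ref{thm:period}:}&A=|G|^s,&X=\hat q,&\varphi=-s\xi,&\zeta=\tau,&\alpha=\beta(s).&
\end{array}
\]
In both cases $AX^{-\alpha}=|G|^s\hat q^{-\beta(s)}$ and $\varphi-\alpha\zeta=-s\xi-\beta(s)\tau$. The hypotheses of Thm.~\ref{thm:renewal} hold by Thm.~\ref{thm:scaling} and Prop.~\ref{prop:beta}. Let $h,\nu,\chi$ be as in that theorem. Let $\Xi_w(z)$ be the sum of $A(wu)$ over all $u\ne\varnothing$ with $\log X(wu)\le z$ if $\alpha>0$, and with $\log X(wu)>z$ if $\alpha<0$. We must show that $\ee^{-\alpha z}\Xi_w(z)\to c_w(s)/(|\alpha|\chi)$.

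First let $|w|=m$ be large, and let $x$, $k$, $y$ be as in \eqref{eq:key}. The identity $q(a_1\cdots a_{n-1})/q(a_1\cdots a_n)=[a_n,\dots,a_1]$ gives
\[
 \hat q(wu)=q(w)\,\bigl(1+\ee^{-\tau(y)}\bigr)\,\ee^{S_k\tau(y)}\,\bigl(1+O(\lambda^m)\bigr).
\]
Together with \eqref{eq:key} this shows that in both cases
\begin{align*}
 A(wu)&=A_w\,\kappa(y)\,\ee^{S_k\varphi(y)}\bigl(1+O(\lambda^m)\bigr),\\
 \log X(wu)&=\log X_w+S_k\zeta(y)+b(y)+O(\lambda^m).
\end{align*}
Here $\kappa\asymp1$ and $b$ are bounded H\"older functions, and $Y_w:=A_wX_w^{-\alpha}$ equals $|\Delta(w)|^sq(w)^{-\beta(s)}$.

Using a Lipschitz partition of unity on the range of $b$, write $\kappa$ as a finite sum of non-negative bounded H\"older functions on whose supports $b$ varies by at most $\lambda^m$. Apply Thm.~\ref{thm:renewal} to each summand. We find that the upper and the lower limit of $|\alpha|\chi\,\ee^{-\alpha z}\,\Xi_w(z)$ as $z\to\infty$ both equal
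\begin{equation}\label{eq:limit}
 Y_w\,h(x)\,\nu(\kappa\ee^{-\alpha b})\,\bigl(1+O(\lambda^m)\bigr).
\end{equation}
On the other hand,
\[
 \sum_{|u|=k}A(wu)X(wu)^{-\alpha}=Y_w\,\mathcal L^k_{\varphi-\alpha\zeta}(\kappa\ee^{-\alpha b})(x)\,\bigl(1+O(\lambda^m)\bigr).
\]
By \eqref{eq:rpf}, the upper and the lower limit of this sum as $k\to\infty$ are also of the form \eqref{eq:limit}. By \eqref{eq:bound} and \eqref{eq:rpf}, both $\ee^{-\alpha z}\Xi_w(z)$ and this sum are at most $CY_w$, for all $z$ and $k$.

Now let $w_0$ be any admissible word. For large $m$, sum over the words $w=w_0u$ of length $m$. By Lem.~\ref{lem:size},
\[
 |G(w_0u)|\asymp|\Delta(w_0u)|\asymp\prod_iu_i^{-3},\qquad
 \hat q(w_0u)\asymp q(w_0u)\asymp\prod_iu_i
\]
whenever $u\neq\varnothing$ and $|w_0u|\le m$, with constants depending on $w_0$ and $m$. Since $3s+\beta(s)>1$, the sum $\sum_wY_w$ is finite, and dominated convergence applies. For the same reason, the sum of $AX^{-\alpha'}$ over the steps $G(w_0u)$ with $|w_0u|\le m$ is finite for some $\alpha'<\alpha$ of the same sign as $\alpha$. These steps therefore contribute only $O(\ee^{\alpha'z})$ to $\Xi_{w_0}(z)$.

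It follows that the upper and lower limits of $|\alpha|\chi\,\ee^{-\alpha z}\,\Xi_{w_0}(z)$ and of the sums in \eqref{eq:cw} for $w_0$ are positive and finite, and that all four agree up to a factor $1+O(\lambda^m)$. As $m$ is arbitrary, they are equal.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor:mink}]
Up to a countable set, $\Omega_w$ is covered by the intervals $\Delta(wu)$ with $|u|=k$. Their total length is comparable to $\sum_{|u|=k}|G(wu)|$, which tends to $0$. So $\Omega_w$ is a null set, and its $\e$-neighbourhood has measure $2\e+\int_0^{2\e}N_w(r)\dd r$. The steps shorter than $\e$ have total length $\int_0^\e N_w(r)\dd r-\e N_w(\e)$. Now insert Thm.~\ref{thm:length}.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor:mean}]
By Prop.~\ref{prop:beta}, $-2<\beta(1)<0$. Thm.~\ref{thm:period} with $s=1$ and $s=0$ shows that the total length and the number of the steps with $Q<q\le2Q$ are asymptotic to positive multiples of $Q^{\beta(1)}$ and $Q^2$. This gives the mean length. By convexity,
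\[
 0=\beta(D)\le(1-D)\beta(0)+D\beta(1)=2-D\delta .
\]
In case of equality $\beta$ is affine on $[0,1]$, hence on $\R$ by analyticity. As $\beta(s)>1-3s$ for all real $s$, it must then be $2-3s$, and so $D=2/3$.
\end{proof}

\end{document}
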